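\documentclass[11pt]{article}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{{\bf Nearly Orthogonal Sets over Arbitrary Fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subset of $\F^d$ is $k$-nearly orthogonal when none of its vectors is orthogonal to itself and any $k+1$ of them contain two orthogonal vectors. We show that there is an absolute constant $\delta>0$ such that over every field $\F$, for all $k \geq 2$ and $d \geq 2^{\sqrt{k}}$, some such set has at least $d^{\delta \sqrt{k}}$ members. Exponents polynomial in $k$ were previously obtained only in a fixed positive characteristic, by Chawin and Haviv and by Haviv, Mattheus, Milojevi\'c, and Wigderson. Over the reals, where the problem was raised by Erd\H{o}s, our result improves on the bound $d^{\Omega(\log k/\log\log k)}$ of Alon and Szegedy (1999). We also improve the dependence on the characteristic in the known bound $d^{\Omega(k/\log k)}$, and we prove that over every finite field this bound has the correct exponent, including the factor $\log k$, for $k \leq d \leq k^{1+\eps}$. The main construction is based on binary quadratic forms, and the upper bound uses the polynomial Freiman--Ruzsa theorem.
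\end{abstract}

\section{Introduction}

Let $\F$ be a field, and equip $\F^d$ with the inner product $\langle x,y\rangle=\sum_{i=1}^d x_iy_i$. Vectors $x$ and $y$ with $\langle x,y\rangle=0$ are called orthogonal, and a vector $x$ with $\langle x,x\rangle\neq 0$ is called non-self-orthogonal. A set of non-self-orthogonal vectors is {\em $k$-nearly orthogonal} if it has no $k+1$ members that are pairwise non-orthogonal. We write $\alpha(d,k,\F)$ for the largest size of such a set in $\F^d$. Pairwise orthogonal members of the set are linearly independent, so the Erd\H{o}s--Szekeres bound on Ramsey numbers~\cite{ES} gives
\begin{equation}\label{eq:Ramsey}
\alpha(d,k,\F)<\binom{d+k}{k}.
\end{equation}
Thus, for a fixed $k$, the quantity $\alpha(d,k,\F)$ grows polynomially in $d$, and the basic question is how the exponent depends on $k$.

Erd\H{o}s asked for the value of $\alpha(d,k,\R)$. Rosenfeld~\cite{Rosenfeld} showed that $\alpha(d,2,\R)=2d$, and F\"uredi and Stanley~\cite{FS} conjectured that the exponent stays bounded as $k$ grows. Alon and Szegedy~\cite{AS} refuted this by proving that
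\begin{equation}\label{eq:AS}
\alpha(d,k,\R)\geq d^{\Omega(\log k/\log\log k)}.
\end{equation}
(Logarithms are binary.) To our knowledge, the order of this exponent has not been improved since. In the other direction, Balla, Letzter, and Sudakov~\cite{BLS} showed that $\alpha(d,k,\R)=O(d^{(k+1)/3})$ for fixed $k$.

The problem over finite fields goes back to Codenotti, Pudl\'ak, and Resta~\cite{CPR}. Chawin and Haviv~\cite{CH} proved that in characteristic $p$ one can reach the exponent $\delta(p)\cdot k^{1/(p-1)}/\log k$ for some $\delta(p)>0$. Haviv, Mattheus, Milojevi\'c, and Wigderson~\cite{HMMW} then extended the case $p=2$ of this result to all primes: for $\F$ of characteristic $p$ and $d\geq k\geq 2$,
\begin{equation}\label{eq:HMMW}
\alpha(d,k,\F)\geq d^{\delta(p)\cdot k/\log k}.
\end{equation}
Both constructions exploit the fact that about a $1/p$ fraction of the pairs of vectors over $\F_p$ are orthogonal, and the constant $\delta(p)$ that comes out of the proof of~\eqref{eq:HMMW} is $O(1/p)$. They give nothing when $p$ is large compared with $k$, or in characteristic zero.

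Following Balla~\cite{Balla}, one may also consider a bipartite version. Let $\beta(d,k,\F)$ be the largest size of a set of non-self-orthogonal vectors of $\F^d$ in which every two subsets $G_1,G_2$ of size $k+1$, disjoint or not, contain orthogonal vectors $v_1\in G_1$ and $v_2\in G_2$. Then $\alpha(d,k,\F)\geq\beta(d,k,\F)$, and the bounds~\eqref{eq:AS} and~\eqref{eq:HMMW} are known to hold for $\beta$ as well~\cite{Balla,CH,HMMW}.

\subsection{Our Contribution}

Our main result gives an exponent polynomial in $k$ with no assumption on the field.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that the following holds for every field $\F$ and all integers $k\geq 2$ and $d$.
\begin{enumerate}
\item\label{itm:large} If $d\geq 2^{\sqrt{k}}$, then $\alpha(d,k,\F)\geq\beta(d,k,\F)\geq d^{\delta\sqrt{k}}$.
\item\label{itm:small} If $d\geq k$, then $\alpha(d,k,\F)\geq\beta(d,k,\F)\geq d^{\delta\sqrt{k}/\log k}$.
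\end{enumerate}
\end{theorem}
\noindent
Over the reals, this raises the exponent in~\eqref{eq:AS} from $\log k/\log\log k$ to $\sqrt{k}$. As an application, we obtain $n$-vertex graphs whose Lov\'asz $\vartheta$-function exceeds the independence number by a factor of $\Omega(n/\log^4 n)$ (see Section~\ref{sec:OR}).

For characteristics below $\sqrt{k}$, the next theorem gives a better exponent. When $d$ is large, it improves the constant $\delta(p)$ of~\eqref{eq:HMMW} by a factor of order at least $\log p$. Its exponent meets that of Theorem~\ref{thm:main} at $p\approx\sqrt{k}$.

\begin{theorem}\label{thm:charp}
There is an absolute constant $\delta>0$ such that for every field $\F$ of characteristic $p>0$ and all integers $k\geq 2$ and $d\geq k^p$,
\[\alpha(d,k,\F)\geq\beta(d,k,\F)\geq d^{\delta\cdot\frac{\log p}{p}\cdot\frac{k}{\log k}}.\]
\end{theorem}

We then turn to the gap between~\eqref{eq:Ramsey} and~\eqref{eq:HMMW}, whose narrowing was proposed in~\cite{HMMW}. The logarithms of the two bounds have the same order only for $d=O(k)$, and at $d=k^{1+\eps}$ they already differ by the full factor of order $\log k$. We show that over finite fields, and for a small $\eps$, it is the lower bound that is correct in this range.

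\begin{theorem}\label{thm:upper}
For every prime $p$ there are constants $\eps,C>0$ such that for every $q=p^e$ and all integers $d\geq k\geq 2$,
\[\alpha(d,k,\F_q)\leq\Big(\frac{p}{p-1}\Big)^{k}\cdot 2^{C\cdot(ed)^{1-\eps}}.\]
Consequently, for every fixed $q$, we have $\alpha(d,k,\F_q)=d^{\Theta(k/\log k)}$ whenever $k\leq d\leq k^{1+\eps}$.
\end{theorem}
\noindent
In particular, the natural strengthening $\alpha(d,k,\F_q)\geq\binom{d+k}{k}^{\Omega(1)}$ of~\eqref{eq:HMMW} is false. For $2k+2\leq d\leq k^{1+\eps}$, the theorem determines $\log\alpha(d,k,\F_q)$ to within a factor of $2+o(1)$ (see Remark~\ref{rem:two}).

We do not determine the exponent when $k$ is fixed and $d$ tends to infinity. Over the reals its order now lies between $\sqrt{k}$ and $k$, and in a fixed positive characteristic it remains between $k/\log k$ and $k$.

\subsection{Proof Overview}

As in~\cite{AS}, our sets consist of random tensor products of vectors from a base family in $\F^t$. What we need from the family is that orthogonal pairs are frequent between every two subfamilies of density at least $2^{-K}$. If their frequency is at least $\eta$, then the resulting exponent has order $K/\log t$, for $k$ of order $K/\eta$. Alon and Szegedy use the family $\{\pm1\}^t$ together with a theorem of Frankl and R\"odl~\cite{FR}, which finds an orthogonal pair in a subfamily of exponentially small density. We observe that it pays to stop at density $2^{-\Theta(\sqrt{t})}$, where orthogonal pairs still have frequency $\Omega(1/\sqrt{t})$. This proves Item~\ref{itm:small} of Theorem~\ref{thm:main}.

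For Item~\ref{itm:large} we take the vectors $((-1)^{Q(x)})_{x\in\F_2^m}$, where $Q$ is a quadratic form. Here $\log t=m$, and we prove that one can take $K=\Omega(m^2)$ with a constant $\eta$. The vectors of $Q$ and $Q'$ are orthogonal as soon as some directional derivative of $Q+Q'$ is identically $1$, and we count such directions by the second moment method. The heart of the proof is a concentration inequality: if no derivative of a random form $Q'$ is much more predictable than that of a uniform form, then the expected number of these directions is close to $1$ for all but a $2^{-\Omega(m^2)}$ fraction of the forms $Q$. An arbitrary large set of forms is reduced to this case by fixing the derivatives along a small subspace.

For Theorem~\ref{thm:upper} we collect pairwise non-orthogonal vectors greedily. If nearly a $1-1/p$ fraction of the remaining pairs are non-orthogonal, a greedy step costs a factor of about $p/(p-1)$. Otherwise the inner product is biased, and this keeps sums of many random members of the set far from uniform. Repeated use of the polynomial Freiman--Ruzsa theorem in successive quotients then lowers the dimension $D$ by a constant factor at a cost of only $2^{D^{1-\eps}}$.

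\subsection{Related Work}

Random tensor products were also used in~\cite{Balla,CH,HMMW} and in the multipartite extension of Nenadov and Verlinde~\cite{NV}. They are an instance of randomized graph products (see~\cite{Feige}). Our analysis of this step adapts a counting argument of Alon and R\"odl~\cite{AR}, which was brought to the present problem in~\cite{HMMW}. Lemma~\ref{lem:cube} is a discrete relative of the equator sampling theorem of Klartag and Regev~\cite{KR} and, like that theorem, is proved by hypercontractivity.

Theorem~\ref{thm:charp} rests on the classical fact that point--hyperplane incidence matrices have low rank in their own characteristic. The corresponding polynomial appears in~\cite{CH} as a tool of the analysis, whereas we use it to define the vectors. The same rank bound underlies the recent explicit Ramsey graphs of Ihringer and Mattheus~\cite{IM} and Verbeken~\cite{Verbeken}.

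The vectors attached to quadratic forms are stabilizer states. Karanjai, Wallman, and Bartlett~\cite{KWB} proved a quadratic lower bound on the memory needed to simulate such states classically, a result similar in spirit to our Theorem~\ref{thm:quad}. Splitting a large set into parts that are pseudo-random inside a restriction is a familiar device (see, e.g.,~\cite{GLMWZ,EKL}).

The link between biased inner products and the Freiman--Ruzsa theorem is due to Ben-Sasson and Ron-Zewi~\cite{BR}, under the name of approximate duality, and was developed in~\cite{BLR,BDL}. These works find subsets between which the inner product is constant, at a cost of $2^{O(D/\log D)}$ in dimension $D$. We need a different conclusion and a smaller cost, and obtain them by iterating a flattening lemma of the type introduced by Bourgain and Gamburd~\cite{BG}.

\subsection{Outline}
Section~\ref{sec:prelim} reduces the lower bounds to the construction of base families. Section~\ref{sec:simple} treats the two simpler families, and Section~\ref{sec:quad} treats quadratic forms and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:upper} contains the proof of Theorem~\ref{thm:upper}.

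\section{Preliminaries}\label{sec:prelim}

For $u_1,\ldots,u_r\in\F^t$, the tensor product $u_1\otimes\cdots\otimes u_r\in\F^{t^r}$ lists all products of one entry from each factor. It satisfies
\begin{equation}\label{eq:tensor}
\langle u_1\otimes\cdots\otimes u_r,\,v_1\otimes\cdots\otimes v_r\rangle=\prod_{i=1}^r\langle u_i,v_i\rangle.
\end{equation}
For a function $\mu$ on a finite set, let $\|\mu\|_2^2=\sum_x\mu(x)^2$. Put $e_p(a)=\exp(2\pi i a/p)$. If $b$ is a non-degenerate bilinear form on a finite $\F_p$-space $G$, and $\mu,\nu$ are distributions on $G$, then the Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{eq:Lindsey}
\Big|\E_{x\sim\mu,\,y\sim\nu}e_p(b(x,y))\Big|\leq|G|^{1/2}\cdot\|\mu\|_2\cdot\|\nu\|_2.
\end{equation}

All our lower bounds come from families of the following kind.

\begin{definition}
Let $(u_x)_{x\in\Omega}$ be a finite family of non-self-orthogonal vectors. We call it {\em $(K,\rho)$-sparse} if for all $A,B\subseteq\Omega$ of density at least $2^{-K}$ in $\Omega$, at most $\rho|A||B|$ pairs $(x,y)\in A\times B$ satisfy $\langle u_x,u_y\rangle\neq0$.
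\end{definition}

\begin{lemma}\label{lem:sample}
Let $k,t\geq2$, and suppose that $\F^t$ contains a $(K,\rho)$-sparse family, where
\[20\log(2k)\leq K\leq\frac{k}{6}\cdot\log\frac1\rho.\]
Then $\beta(d,k,\F)\geq d^{K/(40\log t)}$ for every $d\geq t$.
\end{lemma}

\begin{proof}
Put $s=\lfloor k/2\rfloor\geq k/3$, so that $\rho^{s/2}\leq2^{-K}$. Choose $x_1,\ldots,x_s,y_1,\ldots,y_s\in\Omega$ uniformly and independently. We claim that
\begin{equation}\label{eq:biclique}
\Pr\big[\langle u_{x_i},u_{y_j}\rangle\neq0\text{ for all }i,j\big]\leq2^{-Ks/4}.
\end{equation}
Let $B_i$ be the set of all $y\in\Omega$ for which $u_y$ is orthogonal to none of $u_{x_1},\ldots,u_{x_i}$, with $B_0=\Omega$. Call $i$ {\em slow} if $B_{i-1}$ has density at least $2^{-K}$ and $|B_i|>\rho|B_{i-1}|$. By sparsity, given $x_1,\ldots,x_{i-1}$, the index $i$ is slow with probability less than $2^{-K}$. Hence the probability of having at least $s/2$ slow indices is at most $2^{s-Ks/2}$. If there are fewer, then $B_s$ has density at most $\max(2^{-K},\rho^{s/2})=2^{-K}$. The probability in~\eqref{eq:biclique} is therefore at most $2^{s-Ks/2}+2^{-Ks}$, and the claim follows because $K\geq8$.

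Let $r=\lfloor\log d/\log t\rfloor\geq1$ and $n=\lfloor2^{rK/10}\rfloor$. Choose $z_1,\ldots,z_n$ independently, each as a tensor product of $r$ independent uniform members of the family. These vectors are non-self-orthogonal by~\eqref{eq:tensor}. By~\eqref{eq:tensor} and~\eqref{eq:biclique}, the probability that there are disjoint sets $I,J\subseteq[n]$ of size $s$ with $\langle z_i,z_j\rangle\neq0$ for all $i\in I$ and $j\in J$ is at most $n^{2s}\cdot2^{-rKs/4}<1$.

Fix an outcome with no such $I,J$, and let $\calG=\{z_1,\ldots,z_n\}$. Any two subsets of $\calG$ of size $k+1$ contain disjoint subsets of size $s$, so there is an orthogonal pair between them. Moreover, no vector occurs $2s$ times among the $z_i$. Hence
\[|\calG|\geq\frac nk\geq\frac{2^{rK/10}}{2k}\geq2^{rK/20}\geq d^{K/(40\log t)}.\]
Since $t^r\leq d$, padding with zeros places $\calG$ in $\F^d$.
\end{proof}

Two reductions will be used below. The standard basis shows that $\beta(d,k,\F)\geq d$, so by decreasing $\delta$ we may assume in Theorems~\ref{thm:main} and~\ref{thm:charp} that $k$ exceeds any given absolute constant. In characteristic $2$, both theorems then follow from the bound $\beta(d,k,\F_2)\geq d^{\Omega(k/\log k)}$ for $d\geq k$, proved in~\cite{CH}. We may thus assume in their proofs that the characteristic is not $2$.

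\section{Nearly Orthogonal Sets from Sign Vectors and Hyperplanes}\label{sec:simple}

\subsection{Sign Vectors}

For $f:\{\pm1\}^t\to\R$ and $S\subseteq[t]$, let $\widehat f(S)=\E_x f(x)\prod_{i\in S}x_i$. The hypercontractive inequality (see~\cite[Chapter~9]{OD}) states that for $0<\eta\leq1$,
\begin{equation}\label{eq:hyper}
\sum_{S}\eta^{|S|}\widehat f(S)^2\leq\big(\E|f|^{1+\eta}\big)^{2/(1+\eta)}.
\end{equation}

\begin{lemma}\label{lem:cube}
Let $t$ be a sufficiently large multiple of $4$, let $M=\lfloor\sqrt t/8\rfloor$, and let $\Omega$ be the set of vectors $x\in\{\pm1\}^t$ with $\prod_i x_i=1$. If $A,B\subseteq\Omega$ have density at least $2^{-(M-1)}$ in $\Omega$, then at least a $1/\sqrt{2t}$ fraction of the pairs in $A\times B$ are orthogonal over the integers.
\end{lemma}

\begin{proof}
Let $Z\subseteq\Omega$ be the set of sign vectors with sum zero, and put $\theta=|Z|/2^t\geq1/\sqrt{2t}$. Let $f,g,\psi$ be the indicator functions of $A,B,Z$, scaled to have mean $1$ on $\{\pm1\}^t$. The fraction in question equals $\theta\sum_S\widehat\psi(S)\widehat f(S)\widehat g(S)$.

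Expanding $(1+z)^{t/2}(1-z)^{t/2}$ shows that $\widehat\psi(S)=0$ when $|S|$ is odd, and that for $|S|=2j$,
\[|\widehat\psi(S)|=\binom{t/2}{j}\Big/\binom{t}{2j}\leq\binom{t/2}{j}^{-1}.\]
The three functions are supported on $\Omega$, so their Fourier coefficients do not change when $S$ is complemented. With $W_j=\sum_{|S|=2j}|\widehat f(S)\widehat g(S)|$, the fraction is therefore at least
\[2\theta\cdot\Big(1-\sum_{j=1}^{t/4}\binom{t/2}{j}^{-1}W_j\Big).\]
We have $0\leq f,g\leq2^M$. For $j\leq M$, apply~\eqref{eq:hyper} with $\eta=j/M$ and use Cauchy--Schwarz to get $W_j\leq(M/j)^{2j}\cdot4^j$. The $j$th term of the sum is then at most $(8M^2/(tj))^j\leq8^{-j}$. For $j>M$, Parseval's identity gives $W_j\leq2^M$, while $\binom{t/2}{j}\geq(t/(2M))^M$. The sum is thus at most $1/7+t\cdot(4M/t)^M\leq1/2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item~\ref{itm:small}]
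Let $t$ be the largest power of $2$ with $t\leq k$. The vectors of Lemma~\ref{lem:cube} satisfy $\langle x,x\rangle=t\neq0$ in $\F$, so they form a $(K,\rho)$-sparse family in $\F^t$ with $K=\lfloor\sqrt t/8\rfloor-1$ and $\rho=1-1/\sqrt{2t}$. Since $\log(1/\rho)\geq1/\sqrt t$, Lemma~\ref{lem:sample} applies for large $k$, and it yields the exponent $K/(40\log t)=\Omega(\sqrt k/\log k)$ for every $d\geq k$.
\end{proof}

\subsection{Points and Hyperplanes}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
It is enough to consider $\F=\F_p$ with $p$ odd. Put $m=\lfloor k/18\rfloor$, let $\omega$ be a non-degenerate alternating form on $\Omega=\F_p^{2m}$, and consider the matrix with entries
\[1-\omega(x,y)^{p-1}\qquad(x,y\in\Omega).\]
An entry equals $1$ if $\omega(x,y)=0$ and equals $0$ otherwise. The matrix is symmetric, its diagonal entries are $1$, and by~\eqref{eq:tensor} its rank $r$ is at most $1+(2m)^{p-1}$. As $p$ is odd, it can be written as $\sum_{i=1}^r a_iv_iv_i^{T}$, and each $a_i\in\F_p$ is a sum of two squares. It is therefore the Gram matrix of a family of vectors of length $2r$, which we pad to length $t=k^p$.

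Put $K=(m-1)\log p$. If $A,B\subseteq\Omega$ have density at least $2^{-K}$, then by~\eqref{eq:Lindsey},
\[\Pr_{x\in A,\,y\in B}[\omega(x,y)=0]=\frac1p\sum_{c\in\F_p}\E e_p(c\cdot\omega(x,y))\leq\frac1p+\frac{p^m}{\sqrt{|A||B|}}\leq\frac2p.\]
The family is thus $(K,2/p)$-sparse. Since $\log(p/2)\geq\frac13\log p$, Lemma~\ref{lem:sample} applies for large $k$ and gives the exponent $(m-1)\log p/(40p\log k)$.
\end{proof}

\subsection{Orthogonal Representations}\label{sec:OR}

For a graph $G$, let $\xi_\F(G)$ be the least $d$ for which the vertices can be assigned non-self-orthogonal vectors of $\F^d$ so that distinct non-adjacent vertices receive orthogonal vectors. Let $\overline\chi(G)$ be the clique cover number. In characteristic $p$, the ratio $\overline\chi(G)/\xi_\F(G)$ was shown in~\cite{CH} to reach order $n/\log^p n$ on $n$-vertex graphs. We obtain a polylogarithmic loss over all fields at once. The last assertion below should be compared with the gap $n/2^{O(\sqrt{\log n})}$ of Feige~\cite{Feige}.

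\begin{theorem}
There is an absolute constant $c>0$ such that for every field $\F$ and infinitely many $n$, some $n$-vertex graph $G$ satisfies $\overline\chi(G)/\xi_\F(G)\geq cn/\log^4n$. Moreover, for infinitely many $n$, some $n$-vertex graph has independence number $O(\log^2n)$ and $\vartheta$-function $\Omega(n/\log^2n)$.
\end{theorem}

\begin{proof}
Item~\ref{itm:small} of Theorem~\ref{thm:main} with $d=k$ provides a $k$-nearly orthogonal set in $\F^k$ of size $n\geq2^{\delta\sqrt k}$, so $k=O(\log^2n)$. Let $G$ join its non-orthogonal pairs. Then $\xi_\F(G)\leq k$, and the cliques of $G$ have size at most $k$, whence $\overline\chi(G)\geq n/k$. For $\F=\R$, the inequalities $\vartheta(G)\leq\xi_\R(G)$ and $\vartheta(G)\vartheta(\overline G)\geq n$ of Lov\'asz~\cite{Lovasz} give $\vartheta(\overline G)\geq n/k$, while $\overline G$ has independence number at most $k$.
\end{proof}

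\section{Nearly Orthogonal Sets from Quadratic Forms}\label{sec:quad}

For an $m$-dimensional space $V$ over $\F_2$, let $\calQ(V)$ be the space of functions $Q:V\to\F_2$ of degree at most $2$ with $Q(0)=0$. We call its members {\em forms}. Its dimension is $\binom{m+1}{2}$. Define the integer
\[S(Q)=\sum_{x\in V}(-1)^{Q(x)},\]
and call $Q$ {\em balanced} if $S(Q)=0$. This section is devoted to the following theorem.

\begin{theorem}\label{thm:quad}
Let $m$ be sufficiently large, and let $\calA,\calB\subseteq\calQ(\F_2^m)$ have density at least $2^{-m^2/10^5}$. Then $Q+Q'$ is balanced for at least a $1/32$ fraction of the pairs $(Q,Q')\in\calA\times\calB$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item~\ref{itm:large}]
Let $m=\lfloor\sqrt k\rfloor$, and for $Q\in\calQ(\F_2^m)$ let $u_Q=((-1)^{Q(x)})_{x}\in\F^{2^m}$. The inner product $\langle u_Q,u_{Q'}\rangle$ is the image of $S(Q+Q')$ in $\F$. In particular, $\langle u_Q,u_Q\rangle=2^m\neq0$. By Theorem~\ref{thm:quad}, the family is $(m^2/10^5,31/32)$-sparse. For large $k$, Lemma~\ref{lem:sample} gives $\beta(d,k,\F)\geq d^{\Omega(m)}$ for all $d\geq2^m$.
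\end{proof}

\subsection{Derivatives of Quadratic Forms}

For a form $Q$, the function $B_Q(w,x)=Q(w+x)+Q(w)+Q(x)$ is bilinear, symmetric, and zero for $w=x$. The derivative of $Q$ in direction $w$ is the affine function
\[\partial_wQ(x)=Q(x+w)+Q(x)=B_Q(w,x)+Q(w).\]
For $\sigma\in\F_2$, let $N_\sigma(Q)$ be the number of nonzero $w$ with $\partial_wQ\equiv\sigma$. If $N_1(Q)>0$, then $Q$ is balanced, because some translation changes all its values.

Let $R\subseteq V$ be a subspace of dimension $r$. Two forms lie in the same {\em $R$-class} if their sum is invariant under translations by $R$. Equivalently, they have the same derivatives along all vectors of $R$, or just along a basis of $R$. If $V=R\oplus T$, then restriction to $T$ maps each $R$-class bijectively onto $\calQ(T)$. In particular, every $R$-class $\calC$ satisfies
\begin{equation}\label{eq:class}
|\calC|=2^{-rm+\binom r2}\cdot|\calQ(V)|.
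\end{equation}

\subsection{A Key Lemma}

The next lemma concerns a nonnegative measure $\nu$ whose total mass $|\nu|$ need not be $1$. Integrals with respect to $\nu$ are finite weighted sums over the variable $Q'$.

\begin{lemma}\label{lem:first}
Let $m=\dim V$ be sufficiently large, and put $L=2^{m/20}$. Let $\nu$ be a measure on $\calQ(V)$ such that $|\nu|\leq L$ and $\nu(\partial_wQ'=a)\leq L\cdot2^{-m}$ for every nonzero $w\in V$ and every function $a$. Then all but a $2^{-m^2/100}$ fraction of the forms $Q\in\calQ(V)$ satisfy
\[\Big|\int N_\sigma(Q+Q')\,d\nu-|\nu|\Big|\leq\frac14\qquad\text{for both }\sigma\in\F_2.\]
\end{lemma}

\begin{proof}
For $b\in\F_2$ and $w,x\in V$, consider the character
\[\chi^b_{w,x}(P)=(-1)^{B_P(w,x)+bP(w)}\]
of the additive group $\calQ(V)$. The sum $\sum_x\chi^b_{w,x}(P)$ equals $2^m(-1)^{bP(w)}$ if $\partial_wP$ is constant, and vanishes otherwise. Hence for every form $Q$ and every $w\neq0$,
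\begin{equation}\label{eq:row}
\Big|\sum_{x\in V}\int\chi^b_{w,x}(Q+Q')\,d\nu\Big|\leq2L.
\end{equation}
Since $S(P)^2=\sum_{w,x}\chi^1_{w,x}(P)$, it follows that for every form $Q$,
\begin{equation}\label{eq:S2}
\int S(Q+Q')^2\,d\nu\leq3L\cdot2^m.
\end{equation}

Put $a^b_{w,x}=\int\chi^b_{w,x}(Q')\,d\nu$ if $w$ and $x$ are linearly independent, and $a^b_{w,x}=0$ otherwise. Define
\[F^b(Q)=\sum_{w,x}a^b_{w,x}\cdot\chi^b_{w,x}(Q).\]
We have
\[N_\sigma(P)=2^{-m-1}\sum_{w\neq0}\sum_{x}\big(\chi^0_{w,x}(P)+(-1)^\sigma\chi^1_{w,x}(P)\big),\]
and the terms with $x\in\{0,w\}$ contribute $2^{-m}\big(2^m-1+(-1)^\sigma(S(P)-1)\big)$. Therefore
\[\Big|\int N_\sigma(Q+Q')\,d\nu-|\nu|\Big|\leq\frac{2L+\int|S(Q+Q')|\,d\nu}{2^m}+\frac{|F^0(Q)|+|F^1(Q)|}{2^{m+1}}.\]
By~\eqref{eq:S2} and Cauchy--Schwarz, the first term on the right is $O(L\cdot2^{-m/2})$, which is less than $1/8$. It thus suffices to prove, for each $b$, that
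\begin{equation}\label{eq:goal}
\Pr_Q\big[|F^b(Q)|\geq2^m/8\big]\leq\tfrac12\cdot2^{-m^2/100}.
\end{equation}
We fix $b$ and omit it from the notation. The plan is to approximate $F$ by each of $\Omega(m)$ random subsums whose product has a small second moment.

\medskip\noindent{\bf Partial sums of $F$.}
Removing the two terms with $x\in\{0,w\}$ from~\eqref{eq:row} shows that $|\sum_xa_{w,x}\chi_{w,x}(Q)|\leq4L$ for all $w$ and $Q$. Consequently,
\begin{equation}\label{eq:norm}
\sum_{w,x}a_{w,x}^2=\int F(Q')\,d\nu\leq4L^2\cdot2^m.
\end{equation}
Fix $Q$, and write $c_{w,x}=a_{w,x}\chi_{w,x}(Q)$. We claim that each of the four quantities
\begin{equation}\label{eq:four}
\sum_{w,x}c_{w,x}^2,\qquad\sum_z\Big(\sum_xc_{z,x}\Big)^2,\qquad\sum_z\Big(\sum_wc_{w,z}\Big)^2,\qquad\sum_z\Big(\sum_wc_{w,w+z}\Big)^2
\end{equation}
is $O(L^2\cdot2^{3m/2})$. We have just bounded the first two. The last two are equal, because $c_{w,w+z}=c_{w,z}$. For $b=0$, the third equals the second by the symmetry of $B_P$. For $b=1$, we use the identity $\sum_w\chi_{w,z}(P)=(-1)^{P(z)}S(P)$. It shows that for $z\neq0$, the sum $\sum_wc_{w,z}$ differs by at most $2L$ from
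\[g(z)=\int(-1)^{Q(z)+Q'(z)}S(Q+Q')\,d\nu,\]
whereas for $z=0$ the sum vanishes. By Cauchy--Schwarz and~\eqref{eq:S2},
\[\sum_zg(z)^2=\iint S(Q+Q')S(Q+Q'')S(Q'+Q'')\,d\nu(Q')\,d\nu(Q'')\leq3L2^m\cdot(3L^22^m)^{1/2},\]
and the claim follows.

\medskip\noindent{\bf Random subsums.}
Put $j=\lfloor m/40\rfloor$, let $e_1,f_1,\ldots,e_j,f_j$ be the standard basis of $\F_2^{2j}$, and let $\pi:V\to\F_2^{2j}$ be a uniformly random linear map. For $i\in[j]$, define
\[F_i(Q)=2^{4j}\sum_{\pi(w)=e_i,\ \pi(x)=f_i}a_{w,x}\cdot\chi_{w,x}(Q).\]
With $Q$ still fixed, for $\lambda,\lambda'\in\F_2^{2j}$ let
\[Y_{\lambda,\lambda'}=\sum_{w,x}c_{w,x}(-1)^{\langle\lambda,\pi(w)\rangle+\langle\lambda',\pi(x)\rangle}.\]
Then $F_i(Q)=\sum_{\lambda,\lambda'}(-1)^{\langle\lambda,e_i\rangle+\langle\lambda',f_i\rangle}Y_{\lambda,\lambda'}$ and $Y_{0,0}=F(Q)$. A nonzero pair $(\lambda,\lambda')$ is either linearly independent, or has $\lambda'=0$, or has $\lambda=0$, or has $\lambda=\lambda'$. In these four cases, Parseval's identity shows that $\E_\pi Y_{\lambda,\lambda'}^2$ equals the respective quantity in~\eqref{eq:four}. Hence
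\[\E_\pi\max_{i}|F_i(Q)-F(Q)|\leq\sum_{(\lambda,\lambda')\neq(0,0)}\E_\pi|Y_{\lambda,\lambda'}|\leq2^{4j}\cdot O(L\cdot2^{3m/4})=O(2^{0.9m}).\]
By Markov's inequality, if $|F(Q)|\geq2^m/8$, then with probability at least $1/2$ over $\pi$ we have $|F_i(Q)|\geq2^m/16$ for all $i$. Averaging over $Q$, we obtain
\begin{equation}\label{eq:lowerprod}
\E_{\pi,Q}\prod_{i=1}^jF_i(Q)^2\geq\frac12\cdot\Big(\frac{2^m}{16}\Big)^{2j}\cdot\Pr_Q\big[|F(Q)|\geq2^m/8\big].
\end{equation}

\medskip\noindent{\bf The product of the subsums.}
Now fix $\pi$. Expanding $\prod_iF_i$ gives one term for each tuple $(w_i,x_i)_{i\in[j]}$ with $\pi(w_i)=e_i$ and $\pi(x_i)=f_i$. Its character corresponds to the linear functional
\[Q\mapsto\sum_{i=1}^j\big(B_Q(w_i,x_i)+bQ(w_i)\big).\]
This functional determines the tuple. Indeed, evaluate it at the product $Q=\varphi\cdot\xi$, where $\varphi$ is a coordinate of $\pi$ and $\xi$ is an arbitrary linear function on $V$. Here $B_Q(w,x)=\varphi(w)\xi(x)+\varphi(x)\xi(w)$. The value is thus $\xi(w_i)$ if $\varphi$ is the $f_i$-coordinate, and $\xi(x_i+bw_i)$ if $\varphi$ is the $e_i$-coordinate. So the characters in the expansion are distinct, and Parseval's identity together with~\eqref{eq:norm} yields
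\[\E_Q\prod_{i=1}^jF_i(Q)^2\leq\big(2^{8j}\cdot4L^2\cdot2^m\big)^j\leq\big(4\cdot2^{1.3m}\big)^j.\]
By~\eqref{eq:lowerprod}, the probability in~\eqref{eq:goal} is at most $2\cdot(2^{10-0.7m})^j$. Since $0.7/40>1/100$, this proves~\eqref{eq:goal} for large $m$.
\end{proof}

Applying Lemma~\ref{lem:first} inside hyperplanes also controls the second moment of $N_1$.

\begin{lemma}\label{lem:second}
Let $m=\dim V$ be sufficiently large, and let $Q'$ be a random form on $V$. Suppose that for $s\in\{1,2\}$, all linearly independent $w_1,\ldots,w_s\in V$, and all functions $a_1,\ldots,a_s$,
\[\Pr\big[\partial_{w_i}Q'=a_i\text{ for all }i\in[s]\big]\leq2^{m/25-sm}.\]
Then for all but a $2^{-m^2/200}$ fraction of the forms $Q$, the form $Q+Q'$ is balanced with probability at least $1/8$.
\end{lemma}

\begin{proof}
Write $P=Q+Q'$. Expectations and probabilities below are over $Q'$. By Lemma~\ref{lem:first}, all but a $2^{-m^2/100}$ fraction of the forms $Q$ satisfy
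\begin{equation}\label{eq:mean}
3/4\leq\E N_1(P)\leq5/4.
\end{equation}

Fix $w\neq0$ and a subspace $H$ of dimension $m-1$ that avoids $w$. If $\partial_wP\equiv1$, then $P(h+cw)=P(h)+c$ for $h\in H$ and $c\in\F_2$, and so
\begin{equation}\label{eq:restrict}
N_1(P)=1+N_0(P|_H)+N_1(P|_H).
\end{equation}
For a function $a$, define a measure $\nu_a$ on $\calQ(H)$ by
\[\nu_a(Q'')=2^m\cdot\Pr\big[\partial_wQ'=a+1\text{ and }Q'|_H=Q''\big].\]
The case $s=1$ of the hypothesis gives $|\nu_a|\leq2^{m/25}$. For a nonzero $v\in H$, the functions $\partial_wQ'$ and $\partial_v(Q'|_H)$ determine $\partial_vQ'$, since $\partial_vQ'(h+w)=\partial_vQ'(h)+B_{Q'}(w,v)$. By the case $s=2$, every prescribed derivative along $v$ has $\nu_a$-measure at most $2^{m/25-m}$. Thus $\nu_a$ satisfies the hypothesis of Lemma~\ref{lem:first} on $H$.

Among the forms $Q$ with a given derivative $\partial_wQ=a$, the restriction $Q|_H$ is uniformly distributed. Lemma~\ref{lem:first} and~\eqref{eq:restrict} therefore imply that all but a $2^{-(m-1)^2/100}$ fraction of the forms $Q$ satisfy
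\begin{equation}\label{eq:cond}
\E\big[\mathbf 1_{\partial_wP\equiv1}\cdot N_1(P)\big]\leq3\Pr[\partial_wP\equiv1]+\tfrac12\cdot2^{-m}.
\end{equation}
By the union bound, all but a $2^{-m^2/200}$ fraction of the forms $Q$ satisfy both~\eqref{eq:mean} and, for every $w\neq0$, \eqref{eq:cond}. For such a $Q$, summing over $w$ gives $\E N_1(P)^2\leq3\cdot\frac54+\frac12=\frac{17}{4}$. By Cauchy--Schwarz,
\[\Pr[N_1(P)>0]\geq\frac{(3/4)^2}{17/4}>\frac18.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quad}}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Let $V=\F_2^m$. We show that every set $\calB'\subseteq\calQ(V)$ of density at least $2^{-m^2/40000}$ has a nonempty subset $\calB_0$ such that at least a $1/16$ fraction of the pairs in $\calA\times\calB_0$ have a balanced sum. This suffices, since we can keep removing such subsets from $\calB$ until at least half of $\calB$ is covered.

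Choose a subspace $R$ and an $R$-class $\calC$ that maximize
\[\frac{|\calB'\cap\calC|}{|\calC|}\cdot2^{-m\cdot\dim R/200},\]
and put $\calB_0=\calB'\cap\calC$ and $r=\dim R$. Comparison with the zero subspace shows that $\calB_0\neq\emptyset$ and $r\leq m/200$. Let $Q'$ be uniform in $\calB_0$, and write $V=R\oplus T$. For $s\in\{1,2\}$ and linearly independent $w_1,\ldots,w_s\in T$, prescribing the derivatives of $Q'$ along the $w_i$ confines it to a single class of a subspace of dimension $r+s$. By maximality and~\eqref{eq:class},
\begin{equation}\label{eq:spread}
\Pr\big[\partial_{w_i}Q'=a_i\text{ for all }i\in[s]\big]\leq2^{sm/200}\cdot2^{-sm+sr+\binom s2}\leq2^{m/50+1-sm}.
\end{equation}

Fix any $R$-class, let $Q$ be uniform in it, and write $P=Q+Q'$. For $y\in R$, the function $\partial_yP$ does not depend on the choice of $Q$ and $Q'$, and hence neither do $P(y)$ and $B_P(y,\cdot)$. We may therefore write
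\[S(P)=\sum_{x\in T}(-1)^{P(x)}\phi(x),\qquad\text{where}\quad\phi(x)=\sum_{y\in R}(-1)^{P(y)+B_P(y,x)}\]
is a fixed function. If $\phi\equiv0$, then $P$ is always balanced. Otherwise, pick $x_0\in T$ with $\phi(x_0)\neq0$, and let $P_0(y)=P(y)+B_P(y,x_0)$, a fixed form on $R$. Let $H$ be the subspace of all $h\in T$ for which some $h^*\in R$ satisfies $B_P(y,h)=B_P(y,h^*)$ for all $y\in R$, and choose the map $h\mapsto h^*$ to be linear. The dimension $m'$ of $H$ is at least $m-2r\geq0.99m$.

For $h\in H$, we have $P_0(y)+B_P(y,h)=P_0(y+h^*)+P_0(h^*)$, and thus $\phi(x_0+h)=(-1)^{P_0(h^*)}\phi(x_0)$. For $h\in T\setminus H$, linear duality provides $y_0\in R$ such that $B_P(y_0,\cdot)$ vanishes on $R$ and $B_P(y_0,h)=1$. As $\phi(x_0)\neq0$, we must have $P_0(y_0)=0$. Translation by $y_0$ then changes the sign of every term of $\phi(x_0+h)$, so $\phi(x_0+h)=0$. Altogether,
\[S(P)=\pm\phi(x_0)\cdot S(\widetilde Q+\widetilde Q'),\]
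where $\widetilde Q,\widetilde Q'\in\calQ(H)$ are given by
\[\widetilde Q(h)=Q(x_0+h)+Q(x_0)+P_0(h^*),\qquad\widetilde Q'(h)=Q'(x_0+h)+Q'(x_0).\]

Since $Q|_T$ is uniform in $\calQ(T)$, the form $\widetilde Q$ is uniform in $\calQ(H)$. For $w\in H$, prescribing $\partial_w\widetilde Q'$ prescribes the affine function $\partial_wQ'$ on $x_0+H$, which leaves at most $2^{m-m'}$ possibilities for it on $V$. By~\eqref{eq:spread}, prescribed derivatives of $\widetilde Q'$ along $s\leq2$ independent vectors of $H$ occur with probability at most $2^{m/50+1-sm'}\leq2^{m'/25-sm'}$. Hence Lemma~\ref{lem:second} applies to $\widetilde Q'$.

The class of $Q$ was arbitrary, so for all but a $2^{-(0.99m)^2/200}$ fraction of the forms $Q\in\calQ(V)$, the sum $Q+Q'$ is balanced for at least a $1/8$ fraction of the forms $Q'\in\calB_0$. The exceptional forms make up less than half of $\calA$, and the proof is complete.
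\end{proof}

\section{An Upper Bound over Finite Fields}\label{sec:upper}

Throughout this section $p$ is a fixed prime, all spaces are over $\F_p$, and implicit constants may depend on $p$.

\subsection{Iterated Convolutions}

We rely on two results from additive combinatorics. The energy $E(A)$ of a set $A$ is the number of solutions to $a_1+a_2=a_3+a_4$ in $A$.

\begin{theorem}[Balog--Szemer\'edi--Gowers; see~{\cite[Section~2.5]{TV}}]\label{thm:BSG}
If a nonempty finite subset $A$ of an abelian group satisfies $E(A)\geq|A|^3/M$ with $M\geq2$, then some $A'\subseteq A$ satisfies $|A'|\geq M^{-O(1)}|A|$ and $|A'+A'|\leq M^{O(1)}|A'|$.
\end{theorem}

\begin{theorem}[Gowers, Green, Manners, and Tao~\cite{GGMT1,GGMT2}]\label{thm:PFR}
If a nonempty set $A\subseteq\F_p^D$ satisfies $|A+A|\leq M|A|$ with $M\geq2$, then $A$ is covered by $M^{O(1)}$ cosets of a subspace of size at most $|A|$.
\end{theorem}

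For a distribution $\mu$ on a space $G$, let $H_2(\mu)=-\log\|\mu\|_2^2$ be its collision entropy. Convolving with a distribution cannot decrease $H_2$, and some point has mass at least $2^{-H_2(\mu)}$. We write $\mu^{*s}$ for the $s$-fold convolution of $\mu$, and $\mu/W$ for its image in the quotient $G/W$. The following lemma is a standard combination of the two theorems (cf.~\cite{BG}).

\begin{lemma}\label{lem:flat}
There is a constant $C_0=C_0(p)\geq1$ with the following property. Let $\mu$ be a distribution on a space $G$ of dimension at most $D$, and suppose that $H_2(\mu*\mu)\leq H_2(\mu)+\Delta$, where $\Delta\geq\log(D+2)$. Then some subspace $W$ satisfies $\log|W|\leq H_2(\mu)+C_0\Delta$ and $H_2(\mu/W)\leq C_0\Delta$.
\end{lemma}

\begin{proof}
Put $I=\lceil\log|G|\rceil+1$. For $0\leq i<I$, let $\mu_i$ be the restriction of $\mu$ to the set $A_i=\{x:2^{-i-1}<\mu(x)\leq2^{-i}\}$. The remaining part $\mu'$ of $\mu$ satisfies $\|\mu'*\mu\|_2\leq\|\mu'\|_2\leq\frac12|G|^{-1/2}\leq\frac12\|\mu*\mu\|_2$. So some $i$ has $\|\mu_i*\mu\|_2\geq\|\mu*\mu\|_2/(2I)$. Cauchy--Schwarz on the Fourier side gives $\|\mu_i*\mu\|_2^2\leq\|\mu_i*\mu_i\|_2\|\mu*\mu\|_2$. With $M=16I^4\cdot2^\Delta=2^{O(\Delta)}$, we deduce, using Young's inequality, that
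\[\|\mu\|_2^2/M\leq\|\mu_i*\mu_i\|_2^2\leq\mu(A_i)^2\cdot\|\mu_i\|_2^2.\]
It follows that $\mu(A_i)\geq M^{-1/2}$. Since $\|\mu_i\|_2^2\leq2^{-i}\leq2/|A_i|$, it also follows that $|A_i|\leq2M/\|\mu\|_2^2$. Finally,
\[E(A_i)\geq2^{4i}\cdot\|\mu\|_2^2/M\geq2^{2i-2}\cdot|A_i|/M\geq|A_i|^3/(16M).\]
By Theorems~\ref{thm:BSG} and~\ref{thm:PFR}, an $M^{-O(1)}$ fraction of $A_i$ lies in one coset of a subspace $W$ with $|W|\leq|A_i|$. The values of $\mu$ on $A_i$ differ by a factor of at most $2$, so this coset has mass $M^{-O(1)}$, and $H_2(\mu/W)=O(\Delta)$.
\end{proof}

Put $\gamma=1/(10C_0)$. The next lemma shows that, after passing to a suitable quotient, each halving of the number of summands reduces the entropy by a constant factor.

\begin{lemma}\label{lem:descent}
Let $\mu$ be a distribution on a space $G$ of dimension at most $D$, and suppose that $H_2(\mu^{*2^J})\leq h$ for an integer $J\geq0$. Then some subspace $W$ satisfies
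\[\log|W|\leq\tfrac54h\qquad\text{and}\qquad H_2(\mu/W)\leq\max\big((1-\gamma)^Jh,\ \gamma^{-1}\log(D+2)\big).\]
\end{lemma}

\begin{proof}
We use induction on $J$. If $J=0$ or $\gamma h\leq\log(D+2)$, take $W=\{0\}$. Otherwise, let $\nu=\mu^{*2^{J-1}}$, so that $H_2(\nu)\leq H_2(\nu*\nu)\leq h$. If $H_2(\nu)\leq(1-\gamma)h$, apply the induction hypothesis with $(1-\gamma)h$ in place of $h$. If not, Lemma~\ref{lem:flat} applies to $\nu$ with $\Delta=\gamma h$, and gives a subspace $W_1$ with $\log|W_1|\leq1.1h$ and $H_2(\nu/W_1)\leq h/10$. Apply the induction hypothesis to $\mu/W_1$ with $h/10$ in place of $h$, and let $W\subseteq G$ be the preimage of the subspace obtained. Then $\log|W|\leq1.1h+h/8\leq\frac54h$, and the entropy bound holds because $1/10\leq1-\gamma$.
\end{proof}

We now connect this to inner products. The passage to sums of independent samples is the one used in Bourgain's two-source extractor~\cite{Bourgain}.

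\begin{lemma}\label{lem:bias}
Put $\eps=\gamma/6$. Let $b$ be a non-degenerate symmetric bilinear form on a space $G$ of sufficiently large dimension $D$, and let $\mu$ be a distribution on $G$ with
\[\Pr_{x,y\sim\mu}[b(x,y)\neq0]\leq\Big(1-\frac1p\Big)\big(1-2^{-\sqrt D}\big).\]
Then some subspace of dimension at most $0.9D$ has mass at least $2^{-D^{1-\eps}}$.
\end{lemma}

\begin{proof}
Multiplying a sample by a random nonzero scalar affects neither the hypothesis nor the conclusion, so we may assume that $\mu$ is invariant under such multiplications. Then $f(y)=\E_{x\sim\mu}e_p(b(x,y))$ is real, and
\[\E_{y\sim\mu}f(y)=1-\frac{p}{p-1}\cdot\Pr[b(x,y)\neq0]\geq2^{-\sqrt D}.\]
Let $J=\lfloor\frac15\log D\rfloor\geq1$, $s=2^J$, and $\nu=\mu^{*s}$. As $s$ is even, two applications of Jensen's inequality give
\[\E_{x,y\sim\nu}e_p(b(x,y))=\E_{y\sim\nu}f(y)^s\geq\Big(\E_{y\sim\nu}f(y)\Big)^s=\Big(\E_{x\sim\mu}f(x)^s\Big)^s\geq2^{-s^2\sqrt D}\geq2^{-D^{0.9}}.\]
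By~\eqref{eq:Lindsey}, $H_2(\nu)\leq\frac12D\log p+D^{0.9}\leq0.6D\log p$. Lemma~\ref{lem:descent} provides a subspace $W$ of dimension at most $0.75D$ with $H_2(\mu/W)=O(D^{1-\gamma/5})$. For large $D$, some coset of $W$ thus has mass at least $2^{-D^{1-\eps}}$, and its span has dimension at most $0.75D+1\leq0.9D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\calG\subseteq\F_q^d$ be $k$-nearly orthogonal, and view $\F_q^d$ as an $\F_p$-space of dimension $n=ed\geq k$. Since $|\calG|\leq p^n$, we may assume that $n$ is large. By averaging, there is an $\F_p$-linear map $\tau:\F_q\to\F_p$ such that the form $b(x,y)=\tau(\langle x,y\rangle)$ satisfies $b(x,x)\neq0$ for at least half of the vectors of $\calG$. Let $X_0$ be the set of these vectors. It has no $k+1$ members on which $b$ is pairwise nonzero.

For $X\subseteq X_0$, let $G_X$ be the quotient of the span of $X$ by the radical of the restriction of $b$ to this span. The form $b$ is non-degenerate on $G_X$. The dimension $D(X)$ of $G_X$ is the rank of the matrix $(b(x,y))_{x,y\in X}$, so it does not increase when $X$ shrinks. Vectors of $X$ with the same image in $G_X$ satisfy $b(x,y)=b(x,x)\neq0$, and hence $|X|\leq k\cdot p^{D(X)}$.

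Put $\rho=(1-1/p)(1-1/n)$. Starting from $X=X_0$, we perform one of the following steps as long as $|X|>k\cdot p^{\log^2n}$. Note that this condition forces $D(X)>\log^2n$.
\begin{enumerate}
\item If $b$ is nonzero on at least $\rho|X|^2$ pairs of $X\times X$, select $x\in X$ such that $b(x,y)\neq0$ for at least $\rho|X|$ vectors $y\in X$. Replace $X$ by the set of these vectors, excluding $x$. Its size is at least $\rho|X|-1\geq\rho(1-1/n)|X|$.
\item Otherwise, apply Lemma~\ref{lem:bias} to the image in $G_X$ of the uniform distribution on $X$. This is allowed because $2^{-\sqrt{D(X)}}\leq1/n$. Replace $X$ by the set of its vectors that map into the resulting subspace. This keeps at least a $2^{-D(X)^{1-\eps}}$ fraction of $X$ and multiplies $D(X)$ by at most $0.9$.
\end{enumerate}
The vectors selected in steps of the first kind are distinct and $b$ is pairwise nonzero on them, so there are at most $k$ such steps. The steps of the second kind decrease $\log|X|$ by at most $\sum_{i\geq0}(0.9^in)^{1-\eps}=O(n^{1-\eps})$ in total. When the process stops, we therefore have
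\[\frac{|\calG|}{2}\cdot\Big(1-\frac1p\Big)^k\Big(1-\frac1n\Big)^{2k}\cdot2^{-O(n^{1-\eps})}\leq k\cdot p^{\log^2n}.\]
Since $k\leq n$, the stated bound follows.

For fixed $q$ and $k\leq d\leq k^{1+\eps}$, we have $n^{1-\eps}=O(k^{1-\eps^2})$. The bound is then $2^{O(k)}=d^{O(k/\log k)}$, which matches~\eqref{eq:HMMW}.
\end{proof}

\begin{remark}\label{rem:two}
\normalfont
For fixed $q$ and $2k+2\leq d\leq k^{1+\eps}$, we have
\[\Big(\frac{p}{p-1}\Big)^{(1/2-o(1))k}\leq\alpha(d,k,\F_q)\leq\Big(\frac{p}{p-1}\Big)^{(1+o(1))k}.\]
The lower bound is a first moment calculation. Put $s=k+1$ and $\rho=1-1/p$, and expose $s$ uniform vectors of $\F_p^d$ in turn. A vector lies in the span of its predecessors with probability at most $p^{-s}\leq\rho^s$. If this span has dimension $i$, the vector is orthogonal to none of its predecessors with probability at most $\rho^i$. Summing over the possible sets of positions at which the span grows, we find that the vectors are pairwise non-orthogonal with probability at most $2^s\rho^{\binom s2}$. A uniform vector is non-self-orthogonal with probability at least $1/p$, so for uniform non-self-orthogonal vectors the probability is at most $(2p\rho^{k/2})^s$. Hence there is a sequence of $\lfloor\rho^{-k/2}/(4p)\rfloor$ non-self-orthogonal vectors in which no $s$ terms are pairwise non-orthogonal, and each vector occurs in it at most $k$ times.
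\end{remark}

\end{document}
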